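\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{assum}{Assumption (A)}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Ds}{(-\Delta)^{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Fractional Scalar Field Equations in $\R$]{Non-Uniqueness and a Shooting Principle for \\ Fractional Scalar Field Equations in $\R$}
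\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive solution of $-u''=f(u)$ that vanishes at infinity is unique up to translation, with no structural condition on $f$. We prove that this classical fact fails for $\Ds$ on the line for every $s\in(0,1)$, even among solutions of least action. For $s>\frac14$ it fails for a sum of two subcritical powers. For all $s$, smooth convex nonlinearities can have arbitrarily many ground states, and for $s\geq\frac12$ so can polynomials.

We also identify the part of the ODE theory that survives. Without any convexity or monotonicity of $f$, a positive decaying solution is determined by its maximum. As a consequence, real-analytic superlinear nonlinearities have only finitely many ground states.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

Let $s\in(0,1)$. The subject of this paper is the problem
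\be\label{eq:f}
\Ds u=f(u)\quad\mbox{in $\R$},\qquad u>0,\qquad u\in C_0(\R),
\ee
where $C_0(\R)$ is the space of continuous functions vanishing at infinity. The equation is understood in the sense of distributions, and
$$
\Ds u(x)=C_s\,\mathrm{PV}\!\int_\R\frac{u(x)-u(\xi)}{|x-\xi|^{1+2s}}\,d\xi
$$
is normalized to have the symbol $|\cdot|^{2s}$. Our standing hypothesis is that
\be\label{eq:F}
f\in C^{1,\gamma}_{\mathrm{loc}}([0,\infty))\ \mbox{ for some $\gamma>0$},\qquad f(0)=0,\qquad f'(0)<0 .
\ee
Problem \eqref{eq:f} describes solitary waves of fractional Schr\"odinger and generalized Benjamin--Ono equations, as well as critical nuclei for bistable reactions with L\'evy diffusion. The shape of its solutions is well understood; see, e.\,g., \cite{ChLiLi,FrLe}. A proof of the following statement under \eqref{eq:F} is included in Appendix \ref{sec:planes}.

\begin{prop}[Symmetry]\label{prop:sym}
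After a translation, every solution $u$ of \eqref{eq:f} is even and satisfies $u'(x)<0$ for $x>0$.
\end{prop}

Such a solution will be called {\em centered}. Solutions are always counted up to translation.

\subsection{Failure of Uniqueness}
For $s=1$, problem \eqref{eq:f} has at most one solution for {\em every} $f$; see Berestycki and Lions \cite{BeLi}. There are two separate reasons for this. The first integral forces $u(0)$ to be the first positive zero of $\int_0^tf$, and the initial-value problem then determines $u$ from $u(0)$.

For $s<1$ neither argument is available. For $f(t)=t^p-t$, uniqueness was proved by Amick and Toland \cite{AmTo} when $s=\frac12$ and $p=2$, by Frank and Lenzmann \cite{FrLe} for ground states in the whole subcritical range, and by Fall and Weth \cite{FaWe} for all positive solutions when $p=2$. The passage to other nonlinearities was left as an open problem by Frank, Lenzmann and Silvestre \cite{FrLeSi}; see also the discussion in \cite{JiZeZh}.

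The progress on this problem known to us is all on the affirmative side. Li and Song \cite{LiSo} treat ground states for classes that include certain sums of powers, and An, Peng and Zhong \cite{AnPeZh} treat the logarithmic equation. Jiang, Zeng and Zhou \cite{JiZeZh} prove uniqueness of all positive solutions on the line under a concavity condition. For $s\geq\frac12$, their result covers $f(t)=t^p+\eps t^q-t$ if $r-1\leq p<q\leq 2r-1$ for some $r\in[2,\frac1{1-s}]$. None of these restrictions has a counterpart for $s=1$, and one may ask whether they are needed on the line at all. We show that some restriction is needed for every $s<1$.

To state our results, we write the equation as
\be\label{eq:g}
\Ds u+u=g(u)\quad\mbox{in $\R$},
\ee
and we set $p_*=\frac{1+2s}{1-2s}$ for $s<\frac12$ and $p_*=\infty$ for $s\geq\frac12$.

\begin{assum}
The function $g$ belongs to $C^{1,\gamma}_{\mathrm{loc}}([0,\infty))$ for some $\gamma>0$, and there are $1<p\leq q<p_*$ and $C>0$ such that
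$$
0<p\,g(t)\leq t\,g'(t)\leq C(t^p+t^q)\quad\mbox{for $t>0$}.
$$
\end{assum}

In this case $f(t)=g(t)-t$ satisfies \eqref{eq:F}. With $G(t)=\int_0^tg$, the action is
$$
S_g(v)=\frac12\|v\|^2-\int_\R G(|v|)\,dx,\qquad \|v\|^2=\|(-\Delta)^{s/2}v\|_{L^2}^2+\|v\|_{L^2}^2 .
$$
A {\em ground state} for $g$ is a nonnegative function in $H^s(\R)$ that has least action among all nonzero critical points of $S_g$. Ground states exist and solve \eqref{eq:f}; see Lemma \ref{lem:exist}. Our first main result concerns the simplest nonlinearity beyond a pure power.

\begin{thm}[Two Powers]\label{thm:two}
Let $s\in(\frac14,1)$ and $1<p<p_*-2$. Then there is $q_0\in(p,p_*)$ with the following property. For every $q\in(q_0,p_*)$ there exists $\eps>0$ such that
$$
\Ds u+u=u^p+\eps u^q\quad\mbox{in $\R$}
$$
has at least two ground states.
\end{thm}

For $s\geq\frac12$, every $p>1$ is allowed. The second main result shows that there is no bound on the number of ground states, and it covers all orders $s$.

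\begin{thm}[Arbitrarily Many Ground States]\label{thm:many}
Let $s\in(0,1)$, $1<p<p_*$ and $n\geq1$.
\begin{itemize}
\item[(i)] There is a convex $g\in C^\infty([0,\infty))$ that satisfies {\em\textbf{(A)}} with $q=p$ and has at least $n+1$ ground states.
\item[(ii)] If $s\geq\frac12$, there are integers $q_n>\dots>q_1>p$ and numbers $\eps_1,\dots,\eps_n>0$ such that
$$
g(t)=t^p+\eps_1t^{q_1}+\dots+\eps_nt^{q_n}
$$
has at least $n+1$ ground states.
\end{itemize}
\end{thm}

\begin{remarks*}
1) Taking $s=\frac12$ and $p=2$, we obtain generalized Benjamin--Ono equations with polynomial flux that carry any prescribed number of different positive solitary waves with the same speed and the same action.

2) In case (i), the function $f(t)=g(t)-t$ has exactly one positive zero, and we may change it freely above the maxima of the $n+1$ solutions. Hence, for every $s$, there are smooth {\em bistable} nonlinearities for which \eqref{eq:f} has arbitrarily many solutions.

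3) For the Laplacian in higher dimensions, non-uniqueness is known. D\'avila, del Pino and Guerra \cite{DaPiGu} found it in $\R^3$ for two powers, one of them nearly critical; see also Wei and Wu \cite{WeWu}. Cort\'azar, Garc\'ia-Huidobro and Herreros \cite{CoGaHe} produced many solutions through abrupt changes in the size of the nonlinearity. We borrow both choices of nonlinearity, and the case $s<\frac12$ of Theorem \ref{thm:two} is a fractional counterpart of \cite{DaPiGu}. The range $s>\frac12$ is of a different nature. There $H^s(\R)\subset L^\infty(\R)$, and the local model is the ODE, for which both theorems are false.

4) For the linear problem, a failure of Sturm's theory on the line was exhibited by Andrews and Chen \cite{AnCh}.
\end{remarks*}

\subsection{Shooting Principle and Finiteness}
Our third main result says that only the first of the two ODE arguments breaks down. The second one remains valid for every nonlinearity.

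\begin{thm}[Shooting Principle]\label{thm:shoot}
Let $s\in(0,1)$, assume \eqref{eq:F}, and let $u$ be a centered solution of \eqref{eq:f}.
\begin{itemize}
\item[(i)] If $v$ is a centered solution of \eqref{eq:f} with $v(0)=u(0)$, then $v\equiv u$.
\item[(ii)] Suppose that $f\in C^\infty([0,\infty))$. If $w\in C_0(\R)$ is an even solution of $\Ds w=f'(u)w$ with $w(0)=0$, then $w\equiv0$.
\end{itemize}
\end{thm}

\begin{remark*}
For sufficiently smooth {\em convex} $f$, this follows from \cite[Theorem 1]{FrLeSi}, which deals with linear equations whose potential is monotone in $|x|$. Shooting from the central value was developed for exponential nonlinearities in \cite{AhLe,LaLe}, where the potential is again monotone. In Theorem \ref{thm:shoot}, the potential $f'(u)$ may oscillate arbitrarily.
\end{remark*}

Thus the set of solutions always embeds into $\R$. This has the following consequence.

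\begin{thm}[Finiteness]\label{thm:finite}
Let $s\in(0,1)$. If $g$ satisfies {\em\textbf{(A)}} and extends real-analytically to a neighborhood of $[0,\infty)$, then it has only finitely many ground states.
\end{thm}

In particular, for $s\geq\frac12$ the number of ground states is finite for each polynomial satisfying \textbf{(A)}, but it is unbounded over this class.

\section{Strategy of Proofs and Outlook}

\subsection{Overshooting a Ground State}
Let $u$ be a centered ground state for $g$, and let $c$ be its action. Suppose that we add to $g$ a term that is negligible below some height $\mu>u(0)$ and very large above it. Then $u$ hardly notices the change. For $s=1$ nothing else happens, because no path from $0$ reaches the height $\mu$ while its action stays below $c$.

For $s<1$ there is such a path. The function $|u'|$ vanishes at the origin, so it deforms $u$ without changing $u(0)$. Comparing it with the zero mode $u'$ gives
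\be\label{eq:hankel}
S_g''(u)\big[|u'|,|u'|\big]=-4C_s\int_0^\infty\!\!\int_0^\infty\frac{u'(x)u'(\xi)}{(x+\xi)^{1+2s}}\,dx\,d\xi<0 .
\ee
This interaction between the two half-lines is absent in the local case. Because of it, a steep term placed slightly above $u(0)$ lowers the least action. As the term is switched on, the maximum of the ground state has to jump, and at the jump two ground states coexist. Repeating this with $n$ parameters and applying the Poincar\'e--Miranda theorem, we make $n+1$ ground states coexist.

\subsection{Nodal Domains}
To prove Theorem \ref{thm:shoot}, we extend $u-v$ to a quadrant. A sliding argument in the style of \cite{BeNi} shows that each nodal domain reaches the vertical axis, and the maximum principle shows that it reaches the horizontal one. If $u(0)=v(0)$, this produces infinitely many nested nodal domains around the origin, for which there is no room. Nodal domains of extensions were used for eigenfunctions in \cite{BaKu,FrLe}. For local equations in doubly symmetric planar domains, the use of derivatives of a solution to confine nodal lines goes back to \cite{Da,HoKi}.

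\subsection{Outlook}
We do not decide whether two subcritical powers can have several ground states when $s\leq\frac14$, and our proof gives no explicit value of $q_0$. It would also be interesting to know whether a sum of $n$ powers can have more than $n$ ground states.

\section{Preliminaries}\label{sec:prelim}

\subsection{Regularity}
We use the following estimates from \cite[Propositions 2.8 and 2.9]{Si}, in which $C^\beta(\R)$ denotes the global H\"older space. If $z$ and $\Ds z$ are bounded, then
\be\label{eq:holder}
\|z\|_{C^\beta}\leq C_\beta\big(\|z\|_{L^\infty}+\|\Ds z\|_{L^\infty}\big)\quad\mbox{for $0<\beta<2s$}.
\ee
If in addition $\Ds z\in C^\alpha(\R)$ with $0<\alpha<1$, then $z\in C^\beta(\R)$ for all $\beta<\min\{\alpha+2s,2\}$. We set
$$
\XX=\{z\in C_0(\R)\mid z\in C^\beta(\R)\mbox{ for some $\beta>2s$}\}.
$$
On $\XX$, the operator $\Ds$ is defined pointwise.

Let $u$ solve \eqref{eq:f}. Iterating the estimates above gives $u\in C^\beta(\R)$ for some $\beta>\max\{1,2s\}$. Hence $u'\in C_0(\R)$ and $\Ds u'=f'(u)u'$, where the right side is H\"older continuous. Thus $u,u'\in\XX$. If $f$ is smooth, repeated differentiation shows that $u$ is smooth with bounded derivatives. In that case, every solution $w\in C_0(\R)$ of $\Ds w=f'(u)w$ lies in $\XX\cap C^1(\R)$.

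\subsection{Maximum Principles for the Extension}
Let $\HH=\R\times[0,\infty)$ and $\HH_+=[0,\infty)\times[0,\infty)$. Unless stated otherwise, open sets and boundaries are taken relative to $\HH$. The {\em trace} of $\Omega\subset\HH$ is the set $\{x\mid(x,0)\in\Omega\}$.

The Caffarelli--Silvestre extension \cite{CaSi} of $z\in C_0(\R)$ is denoted by the corresponding capital letter:
$$
Z(\cdot,y)=P_y*z,\qquad P_y(x)=\frac{b_s\,y^{2s}}{(x^2+y^2)^{\frac{1+2s}2}},\qquad\int_\R P_y\,dx=1 .
$$
It is continuous on $\HH$ and tends to zero at infinity. For $y>0$ it is real-analytic and solves
\be\label{eq:ext}
Z_{xx}+Z_{yy}+\frac{1-2s}{y}Z_y=0,
\ee
so that the strong maximum principle holds there. For $z\in\XX$, writing $z-Z$ in terms of second differences and using dominated convergence, we get
\be\label{eq:dtn}
\lim_{y\to0^+}\frac{z(x)-Z(x,y)}{y^{2s}}=\frac{b_s}{C_s}\Ds z(x).
\ee

\begin{lem}\label{lem:mp}
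Let $z\in\XX$, and let $\Omega\subset\HH$ be open with trace $E$. Assume that $Z\leq0$ on $\pt\Omega$ and that $Z$ is positive somewhere in $\Omega$. Then there is $x_0\in E$ with $z(x_0)>0$ and
$$
\Ds z(x_0)\geq C_s\,z(x_0)\int_{\R\setminus E}\frac{d\xi}{|x_0-\xi|^{1+2s}}\geq0 .
$$
\end{lem}

\begin{proof}
Since $z\leq0$ on $\pt E$, the function $\tilde z=z_+\mathbf 1_E$ belongs to $C_0(\R)$. We have $Z\leq\tilde Z$ on $\pt\Omega$ and on $E\times\{0\}$, and hence in $\Omega$ by the maximum principle. Therefore $M=\max\tilde z$ is positive, and it is attained at some $x_0\in E$. For small $y$ we have $(x_0,y)\in\Omega$, and so
$$
z(x_0)-Z(x_0,y)\geq M-\tilde Z(x_0,y)\geq M\int_{\R\setminus E}P_y(x_0-\xi)\,d\xi .
$$
We divide by $y^{2s}$ and apply \eqref{eq:dtn} and Fatou's lemma.
\end{proof}

The next statement is a form of the Hopf lemma of Cabr\'e and Sire \cite{CabSi}.

\begin{lem}\label{lem:hopf}
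Let $z\in\XX$ satisfy $z(x_0)=\Ds z(x_0)=0$, and assume that $Z\leq0$ in a neighborhood of $(x_0,0)$. Then $z\equiv0$.
\end{lem}

\begin{proof}
Choose $r>0$ such that $Z\leq0$ on the rectangle $[x_0-2r,x_0+2r]\times[0,r]$ and near it. If $z\not\equiv0$, then analyticity and the strong maximum principle give $Z<0$ on the top side. The function
$$
B(x,y)=y^{2s}\Big(r^2-(x-x_0)^2+\frac{y^2}{2+2s}\Big)
$$
solves \eqref{eq:ext} and is nonpositive on the other three sides. Hence $Z\leq-\eps B$ in the rectangle for some $\eps>0$. Now \eqref{eq:dtn} yields $\Ds z(x_0)>0$, a contradiction.
\end{proof}

\section{Setting up the Variational Problem}

\subsection{Existence and Bounds}
Let $g$ satisfy \textbf{(A)}. By the Sobolev embedding, $S_g$ is of class $C^2$ on $H^s(\R)$. We set
$$
N_g(v)=S_g'(v)v=\|v\|^2-\int_\R g(|v|)|v|\,dx .
$$
The function $g(t)/t^p$ is positive and nondecreasing. Consequently, for each $v\neq0$ there is a unique $t_v>0$ with $N_g(t_vv)=0$, and $t\mapsto S_g(tv)$ increases on $[0,t_v]$ and decreases afterwards. In particular, $t_v-1$ has the sign of $N_g(v)$. We define
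$$
c(g)=\inf_{v\neq0}\,\max_{t\geq0}S_g(tv)=\inf\{S_g(v)\mid v\neq0,\ N_g(v)=0\}.
$$
This number does not increase when $g$ is increased. From $(p+1)G(t)\leq tg(t)$ we obtain
\be\label{eq:ar}
S_g(v)\geq\Big(\frac12-\frac1{p+1}\Big)\|v\|^2\quad\mbox{if $N_g(v)=0$}.
\ee

For $\omega>0$, let $K_\omega$ be the kernel of $(\Ds+\omega)^{-1}$. It is the Laplace transform in time of the fractional heat kernel. Hence it is positive, even and decreasing in $|x|$, with $\int K_\omega=1/\omega$. By the scaling of the heat kernel,
\be\label{eq:K}
K_\omega\in L^r(\R)\quad\mbox{if $1\leq r<\infty$ and $1-\tfrac1r<2s$}.
\ee
The following lemma is standard.

\begin{lem}\label{lem:exist}
Ground states for $g$ exist, and their action is $c(g)>0$. Each ground state $u$ belongs to $H^{1+2s}(\R)$ and solves \eqref{eq:f} with $f(t)=g(t)-t$. Moreover, $\|u\|_{L^\infty}$ is bounded in terms of $s$, the constants $p,q,C$ in {\em\textbf{(A)}}, and an upper bound for $c(g)$.
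\end{lem}

\begin{proof}
By the Sobolev embedding, $\|v\|$ is bounded away from zero on $\{v\neq0\mid N_g(v)=0\}$. Thus $c(g)>0$. Symmetric-decreasing rearrangement does not increase $\|v\|$; see \cite{AlLi}. So there is a minimizing sequence of symmetric-decreasing functions $v_k$ with $N_g(v_k)=0$, and it is bounded by \eqref{eq:ar}.

Since $v_k(x)\leq C|x|^{-1/2}$, a subsequence converges to some $v$ weakly in $H^s$ and strongly in $L^{p+1}\cap L^{q+1}$. As $\int g(v_k)v_k=\|v_k\|^2$, we have $v\neq0$. Furthermore, $S_g(tv)\leq\liminf S_g(tv_k)\leq c(g)$ for all $t$. Hence $u=t_vv$ is a minimizer. The Lagrange multiplier vanishes, because
$$
N_g'(u)u=\int_\R\big(g(u)-ug'(u)\big)u\,dx<0 .
$$
Every nonzero critical point satisfies $N_g=0$, so $u$ is a ground state.

Now let $u$ be any ground state. Then $u=K_{1/2}*(g(u)-\frac12u)\leq CK_{1/2}*u^q$. Since $q<p_*$, we can choose $\sigma$ with $\frac{q-1}{q+1}<\sigma<\min\{1,2s\}$. By \eqref{eq:K} and Young's inequality, a bound for $u$ in $L^\rho$ with $\rho\geq q+1$ gives a bound in $L^{\tilde\rho}$, where $1/\tilde\rho=(q/\rho-\sigma)_+$. Each such step lowers $1/\rho$ by at least $\sigma-\frac{q-1}{q+1}$ until it reaches zero. Together with \eqref{eq:ar}, this proves the bound in $L^\infty$.

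By \eqref{eq:holder}, the function $u\in L^2$ is uniformly continuous, so $u\in C_0(\R)$. Also $u=K_1*g(u)>0$. Finally, $u\in H^\beta$ with $0\leq\beta\leq1$ implies $g(u)\in H^\beta$ and thus $u\in H^{\beta+2s}$. By iteration, $u\in H^{1+2s}(\R)$.
\end{proof}

\subsection{Compactness}
In the next lemma, the nonlinearities only have to converge on the range of the solutions.

\begin{lem}\label{lem:compact}
Let $g$ and $g_k$ satisfy {\em\textbf{(A)}} with the same exponent $p$, and let $u_k$ be a centered ground state for $g_k$. Assume that $u_k(0)$ is bounded and that
$$
\sup_{0<t\leq u_k(0)}\frac{|g_k(t)-g(t)|}{t^p}\to0,\qquad\limsup_{k\to\infty}c(g_k)\leq c(g).
$$
Then, along a subsequence, $c(g_k)\to c(g)$ and $u_k$ converges uniformly and in $H^s(\R)$ to a centered ground state for $g$.
\end{lem}

\begin{proof}
By \eqref{eq:ar}, the sequence is bounded in $H^s$, so that $u_k(x)\leq C\min\{1,|x|^{-1/2}\}$. It is equicontinuous by \eqref{eq:holder}. Hence a subsequence converges uniformly, and weakly in $H^s$, to a symmetric-decreasing solution $u$ of \eqref{eq:g}. At the maximum point,
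$$
u_k(0)\leq g_k(u_k(0))\leq Cu_k(0)^p,
$$
and therefore $u\neq0$. By dominated convergence, $\int G_k(u_k)\to\int G(u)$ and
$$
\|u_k\|^2=\int_\R g_k(u_k)u_k\,dx\to\int_\R g(u)u\,dx=\|u\|^2 .
$$
Thus $u_k\to u$ in $H^s$, and $c(g)\leq S_g(u)=\lim c(g_k)\leq c(g)$.
\end{proof}

Let $I$ be a compact metric space. We call $(g_\lambda)_{\lambda\in I}$ a {\em continuous family} if all $g_\lambda$ satisfy \textbf{(A)} with the same $p,q,C$, and if $(\lambda,t)\mapsto g_\lambda(t)/t^p$ extends continuously to $I\times[0,\infty)$. For each bounded $v\in H^s(\R)$, both $S_{g_\lambda}(v)$ and $N_{g_\lambda}(v)$ are then continuous in $\lambda$.

\begin{cor}\label{cor:compact}
For a continuous family, $\lambda\mapsto c(g_\lambda)$ is continuous. The set of pairs $(\lambda,u)$, where $u$ is a centered ground state for $g_\lambda$, is compact in $I\times(H^s(\R)\cap C_0(\R))$.
\end{cor}

\begin{proof}
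Let $\lambda_k\to\lambda$, and let $u$ be a ground state for $g_\lambda$. For large $k$ we have $N_{g_{\lambda_k}}(2u)<0$, and hence
$$
c(g_{\lambda_k})\leq\max_{0\leq t\leq2}S_{g_{\lambda_k}}(tu)\to c(g_\lambda).
$$
By Lemma \ref{lem:exist}, the ground states for $g_{\lambda_k}$ are uniformly bounded. Both claims now follow from Lemma \ref{lem:compact}.
\end{proof}

\section{Non-Uniqueness of Ground States}

\subsection{The Overshooting Lemma}
For $g$ satisfying \textbf{(A)}, we compare the two heights
\begin{align*}
M(g)&=\max\{u(0)\mid\mbox{$u$ is a centered ground state for $g$}\},\\
M^*(g)&=\sup\{\|v\|_{L^\infty}\mid v\in H^s(\R)\cap C_0(\R),\ S_g(v)<c(g),\ N_g(v)>0\}.
\end{align*}
The maximum exists by Corollary \ref{cor:compact}, and the supremum may be infinite.

\begin{lem}\label{lem:over}
For every $s\in(0,1)$, we have $M(g)<M^*(g)$.
\end{lem}

\begin{proof}
Let $u$ be a centered ground state with $u(0)=M(g)$, and set $\phi=|u'|$. Then $\phi\in H^s(\R)\cap C_0(\R)$ and $\phi(0)=0$. Differentiating the equation gives $S_g''(u)[u',u']=0$. Since $\phi^2=(u')^2$, it follows that
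$$
S_g''(u)[\phi,\phi]=\frac{C_s}2\int_\R\!\int_\R\frac{(\phi(x)-\phi(\xi))^2-(u'(x)-u'(\xi))^2}{|x-\xi|^{1+2s}}\,dx\,d\xi .
$$
The numerator vanishes if $x\xi>0$, and it equals $-4\phi(x)\phi(\xi)$ if $x\xi<0$. This proves \eqref{eq:hankel}. For small $\eps>0$ we therefore have
\begin{align*}
S_g(u-\eps\phi)&=c(g)+\tfrac12\eps^2S_g''(u)[\phi,\phi]+o(\eps^2)<c(g),\\
N_g(u-\eps\phi)&=\eps\int_\R\big(ug'(u)-g(u)\big)\phi\,dx+o(\eps)>0 .
\end{align*}
Both inequalities persist for $v=(1+\eta)(u-\eps\phi)$ with small $\eta>0$, and $v(0)=(1+\eta)M(g)$.
\end{proof}

\subsection{Adding a Steep Term}
Fix $p\in(1,p_*)$. Let $\zeta\in C_c^\infty(\R)$ be positive on $(1,2)$ and zero elsewhere. For $\ell>p$, we let $\kappa_\ell$ be one of the functions
\be\label{eq:kappa}
\kappa_\ell(t)=\ell\int_\R(t-\sigma)_+^p\,\zeta(\sigma)\,d\sigma\qquad\mbox{or}\qquad\kappa_\ell(t)=t^\ell,
\ee
where the second choice is allowed only for $s\geq\frac12$. The first one is smooth and convex, vanishes on $[0,1]$, and satisfies $t\kappa_\ell'(t)\leq C_\ell t^p$. In both cases $t\kappa_\ell'\geq p\kappa_\ell\geq0$, so that adding a rescaled copy of $\kappa_\ell$ preserves \textbf{(A)}. As $\ell\to\infty$,
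\be\label{eq:steep}
\sup_{0<t\leq\theta}\frac{\kappa_\ell(t)}{t^p}\to0\quad\mbox{for $\theta<1$},\qquad\inf_{t\geq\theta}\kappa_\ell(t)\to\infty\quad\mbox{for $\theta>1$}.
\ee

\begin{definition*}
For a continuous family $(g_\lambda)_{\lambda\in[0,1]^n}$, consider the compact set
$$
\Sigma=\{(\lambda,u(0))\mid\mbox{$u$ is a centered ground state for $g_\lambda$}\}\subset[0,1]^n\times\R .
$$
The family is \textbf{separated} if $\Sigma$ is the disjoint union of compact sets $\Sigma_0,\dots,\Sigma_n$ such that
\be\label{eq:faces}
\lambda_j>0\ \mbox{ on $\Sigma_j$}\quad\mbox{and}\quad\lambda_j<1\ \mbox{ on $\Sigma_{j-1}$}\qquad\mbox{for $j=1,\dots,n$}.
\ee
\end{definition*}

A single function satisfying \textbf{(A)} forms a separated family with $n=0$.

\begin{lem}\label{lem:miranda}
A separated family over $[0,1]^n$ has a member with at least $n+1$ ground states. Its parameter satisfies $\lambda_j>0$ for all $j$.
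\end{lem}

\begin{proof}
Let $\Lambda_j$ be the projection of $\Sigma_j$ to the cube. These compact sets cover the cube. Put $\psi_j=(\eps-\dist(\cdot,\Lambda_j))_+$, with $\psi_j=0$ if $\Lambda_j$ is empty. If $\eps>0$ is small, then \eqref{eq:faces} shows that $\psi_j=0$ on the face $\{\lambda_j=0\}$ and $\psi_{j-1}=0$ on the face $\{\lambda_j=1\}$. Hence $\psi_j-\psi_{j-1}$ is nonpositive on the first face and nonnegative on the second.

By the Poincar\'e--Miranda theorem, there is a point $\lambda$ with $\psi_0(\lambda)=\dots=\psi_n(\lambda)$. One of these numbers equals $\eps$, so $\lambda$ lies in every $\Lambda_j$. The sets $\Sigma_j$ are disjoint, and thus $g_\lambda$ has $n+1$ ground states with different maxima. Finally, $\lambda_j>0$ by \eqref{eq:faces}.
\end{proof}

\begin{lem}\label{lem:step}
Let $(g_\lambda)_{\lambda\in[0,1]^n}$ be a separated family with exponent $p$. There is a continuous function $\mu>0$ on $[0,1]^n$ such that, for all sufficiently large $\ell$, the family
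$$
g^\ell_{\lambda,\tau}(t)=g_\lambda(t)+\tau\,\kappa_\ell\big(t/\mu(\lambda)\big),\qquad(\lambda,\tau)\in[0,1]^{n+1},
$$
is separated.
\end{lem}

\begin{proof}
\textbf{Step 1.} By Corollary \ref{cor:compact}, the function $M(g_\lambda)$ is upper semicontinuous and $M^*(g_\lambda)$ is lower semicontinuous. By Lemma \ref{lem:over}, near each point of the cube some constant lies strictly between them. We glue these constants with a partition of unity. By compactness, this gives a continuous function $\mu$ and a number $\theta<1$ such that
\be\label{eq:mu}
M(g_\lambda)<\theta\mu(\lambda)<\mu(\lambda)<M^*(g_\lambda)\quad\mbox{for all $\lambda$}.
\ee
For each $\ell$, the functions $g^\ell_{\lambda,\tau}$ form a continuous family. We denote its set $\Sigma$ by $\Sigma^\ell$. We also fix pairwise disjoint open neighborhoods $O_j$ of the sets $\Sigma_j$ on which the inequalities \eqref{eq:faces} still hold.

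\medskip
\textbf{Step 2.} We claim that, for large $\ell$, every $(\lambda,\tau,m)\in\Sigma^\ell$ with $m\leq\theta\mu(\lambda)$ satisfies
\be\label{eq:low}
m<\theta\mu(\lambda),\qquad(\lambda,m)\in O_0\cup\dots\cup O_n,\qquad\tau<1 .
\ee
Otherwise there are $\ell_k\to\infty$ and points $(\lambda^k,\tau_k,m_k)$ of this kind that violate \eqref{eq:low}. We may assume that $\lambda^k\to\lambda$. Write $g_k$ for the corresponding nonlinearities. Then $c(g_k)\leq c(g_{\lambda^k})\to c(g_\lambda)$. By the first limit in \eqref{eq:steep}, Lemma \ref{lem:compact} applies with $g=g_\lambda$. Along a subsequence, we obtain
\be\label{eq:limit}
m_k\to m\quad\mbox{with $(\lambda,m)\in\Sigma$},\qquad c(g_k)\to c(g_\lambda).
\ee
In view of \eqref{eq:mu}, the first two properties in \eqref{eq:low} hold for large $k$. Hence $\tau_k=1$ for large $k$.

By \eqref{eq:mu}, there is $v\in H^s(\R)\cap C_0(\R)$ with
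$$
\|v\|_{L^\infty}>\mu(\lambda),\qquad S_{g_\lambda}(v)<c(g_\lambda),\qquad N_{g_\lambda}(v)>0 .
$$
For large $k$ we have $|v|/\mu(\lambda^k)\geq\theta'>1$ on a fixed interval. The second limit in \eqref{eq:steep} thus gives $N_{g_k}(v)<0$, whereas $N_{g_{\lambda^k}}(v)>0$. Consequently,
$$
c(g_k)\leq\max_{0\leq t\leq1}S_{g_k}(tv)\leq\max_{0\leq t\leq1}S_{g_{\lambda^k}}(tv)=S_{g_{\lambda^k}}(v)\to S_{g_\lambda}(v)<c(g_\lambda).
$$
This contradicts \eqref{eq:limit} and proves the claim.

\medskip
\textbf{Step 3.} For large $\ell$, we define
\begin{align*}
\Sigma^\ell_j&=\{(\lambda,\tau,m)\in\Sigma^\ell\mid m<\theta\mu(\lambda),\ (\lambda,m)\in O_j\}\quad\mbox{for $0\leq j\leq n$},\\
\Sigma^\ell_{n+1}&=\{(\lambda,\tau,m)\in\Sigma^\ell\mid m>\theta\mu(\lambda)\}.
\end{align*}
By Step 2, these sets form a partition of $\Sigma^\ell$ into relatively open sets. Hence they are compact. The inequalities \eqref{eq:faces} for $j\leq n$ hold by the choice of the $O_j$. On $\Sigma_n^\ell$ we have $\tau<1$ by \eqref{eq:low}. On $\Sigma^\ell_{n+1}$ we have $\tau>0$, because $\tau=0$ would give $m\leq M(g_\lambda)<\theta\mu(\lambda)$.
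\end{proof}

\subsection{Proof of Theorem \ref{thm:many}}
For (i), we start from $g_0(t)=t^pe^{-1/t}$. This function is smooth on $[0,\infty)$ and satisfies \textbf{(A)} with $q=p$. It is convex, since
$$
g_0''(t)=\Big(\frac{p(p-1)}{t^2}+\frac{2(p-1)}{t^3}+\frac1{t^4}\Big)g_0(t).
$$
We apply Lemma \ref{lem:step} $n$ times with the first choice in \eqref{eq:kappa}, which preserves all these properties. Then we invoke Lemma \ref{lem:miranda}.

For (ii), we start from $g_0(t)=t^p$ and use the second choice in \eqref{eq:kappa}, with increasing integers $\ell=q_1,\dots,q_n$. The coefficient of $t^{q_j}$ is a positive multiple of $\lambda_j$, and $\lambda_j>0$ by Lemma \ref{lem:miranda}. \hfill$\qed$

\subsection{Proof of Theorem \ref{thm:two}}
For $s\geq\frac12$, we apply Lemma \ref{lem:step} once, with $g_0(t)=t^p$ and $\kappa_q(t)=t^q$. The lemma holds for all large real $q$, and Lemma \ref{lem:miranda} gives the assertion.

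Now let $\frac14<s<\frac12$. For $q\in(p,p_*)$ and $\lambda\geq0$, let $u$ be a centered ground state for $g(t)=\lambda t^p+t^q$. All constants below are independent of $q$ and $u$. Inserting a fixed test function, we get $c(g)\leq c(t^q)\leq C$. Hence $\|u\|\leq C$ by \eqref{eq:ar}, and $u$ is bounded in $L^2\cap L^{p_*+1}$.

\medskip
\textbf{Step 1.} The function $\sigma\mapsto\max_tS_g(tu(\cdot/\sigma))$ is minimal at $\sigma=1$, where the maximum in $t$ is nondegenerate and located at $t=1$. Thus $\pt_\sigma S_g(u(\cdot/\sigma))=0$ at $\sigma=1$. Combining this with $N_g(u)=0$, we obtain the Pohozaev identity
\be\label{eq:poho}
s\int_\R u^2\,dx=\alpha_p\lambda\int_\R u^{p+1}\,dx+\alpha_q\int_\R u^{q+1}\,dx,\qquad\alpha_r=\frac1{r+1}-\frac1{p_*+1}.
\ee

\medskip
\textbf{Step 2.} We have $c(g)\leq c(\lambda t^p)=C\lambda^{-2/(p-1)}$, so $\|u\|\to0$ as $\lambda\to\infty$, uniformly in $q$. Hence we can fix $\lambda_1>0$ such that $\int u^{q+1}\leq\frac12\|u\|^2$ for $\lambda=\lambda_1$. For this value of $\lambda$,
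$$
\tfrac12\|u\|^2\leq\lambda_1\int_\R u^{p+1}\,dx\leq C\|u\|^{p+1}.
$$
It follows that $\|u\|$ and $\|u\|_{L^{p+1}}$ are bounded away from zero. By interpolation between $L^2$ and $L^{p_*+1}$, there is $\eta_0>0$ such that $\|u\|_{L^2}\geq\eta_0$ whenever $\lambda=\lambda_1$.

\medskip
\textbf{Step 3.} Let $\lambda\in[0,\lambda_1]$. Since $u(x)\leq C|x|^{-1/2}$, there is a fixed $R$ such that $g(u)\leq\frac12u$ for $|x|\geq R$. Put $\rho=g(u)\mathbf 1_{[-R,R]}$. Then
$$
K_1*\rho\leq u\leq K_{1/2}*\rho .
$$
The first inequality gives $u\geq K_1(2R)\|\rho\|_{L^1}$ on $[-R,R]$, and so $\|\rho\|_{L^1}\leq C\|u\|_{L^2}$. The second inequality and \eqref{eq:K} then yield
$$
\|u\|_{L^r}\leq C_r\|u\|_{L^2}\quad\mbox{for $1\leq r<\tfrac12(p_*+1)$}.
$$
We claim that
\be\label{eq:a}
\int_\R u^{p+1}\,dx\leq C\|u\|_{L^2}^a\quad\mbox{for some $a>2$}.
\ee
If $p+1<\frac12(p_*+1)$, we take $a=r=p+1$. Otherwise, H\"older's inequality gives
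$$
\int_\R u^{p+1}\,dx\leq\|u\|_{L^r}^a\|u\|_{L^{p_*+1}}^{p+1-a}\quad\mbox{with}\quad\frac ar+\frac{p+1-a}{p_*+1}=1 .
$$
As $r\uparrow\frac12(p_*+1)$, we have $a\to p_*-p>2$. This proves \eqref{eq:a}.

\medskip
\textbf{Step 4.} By \eqref{eq:poho} and \eqref{eq:a}, for $\lambda\in[0,\lambda_1]$ we have
$$
s\|u\|_{L^2}^2\leq C_1\lambda\|u\|_{L^2}^a+C_1\alpha_q .
$$
Fix $\eta\in(0,\eta_0)$ with $C_1\lambda_1\eta^a\leq\frac s2\eta^2$. Then choose $q_0$ such that $C_1\alpha_q<\frac s2\eta^2$ for $q\in(q_0,p_*)$. For such $q$, no ground state has $\|u\|_{L^2}=\eta$. All ground states have $\|u\|_{L^2}<\eta$ if $\lambda=0$, and all have $\|u\|_{L^2}>\eta$ if $\lambda=\lambda_1$.

Let $\Lambda_-$ and $\Lambda_+$ be the sets of $\lambda\in[0,\lambda_1]$ for which some ground state satisfies $\|u\|_{L^2}\leq\eta$ and $\|u\|_{L^2}\geq\eta$, respectively. They are nonempty, they cover the interval, and they are closed by Corollary \ref{cor:compact}. So they have a common point $\lambda$. This point is positive, and at it there are two ground states. Multiplication by $\lambda^{1/(p-1)}$ turns them into ground states for $t^p+\eps t^q$ with $\eps=\lambda^{-(q-1)/(p-1)}$. \hfill$\qed$

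\section{Shooting Principle and Finiteness}

\subsection{A Lemma on Nodal Domains}
Let $h\in\XX$ be even, with extension $H$. By a {\em nodal domain} we mean a connected component of $\{H\neq0\}\cap\HH_+$. The {\em axis} is the set $\{0\}\times[0,\infty)$.

\begin{lem}\label{lem:nodal}
Let $h\in\XX$ be even, and suppose that $|\Ds h|\leq L|h|$ on $\R$ for some $L>0$. If every nodal domain meets the axis and $h(0)=0$, then $h\equiv0$.
\end{lem}

\begin{proof}
Suppose that $h\not\equiv0$.

\medskip
\textbf{Step 1.} Let $\Omega$ be a nodal domain, with trace $E\subset[0,\infty)$. The union of $\Omega$ and its mirror image is open in $\HH$, and $H$ vanishes on its boundary. We apply Lemma \ref{lem:mp} to $h$ or $-h$ on this set. It shows that $E\neq\emptyset$ and that, for some $x_0$,
\be\label{eq:measure}
L\geq C_s\int_{\R\setminus(E\cup-E)}\frac{d\xi}{|x_0-\xi|^{1+2s}}\geq C_s\int_{|\xi|>|E|}\frac{d\xi}{|\xi|^{1+2s}}=\frac{C_s}{s}|E|^{-2s}.
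\ee
Thus the measures of the traces of all nodal domains have a common positive lower bound.

\medskip
\textbf{Step 2.} The set $\Omega$ is connected and open in $\HH_+$. It meets both sides of the quadrant and does not contain the origin. Hence it contains a simple polygonal arc $\Gamma$ that joins a point $(0,y_\Omega)$ to a point $(x_\Omega,0)$, where $x_\Omega,y_\Omega>0$, and that otherwise runs in the open quadrant. By the Jordan curve theorem, $\HH_+\setminus\Gamma$ has two components. The bounded one, $D$, is a neighborhood of the origin in $\HH_+$, and its trace is $[0,x_\Omega)$.

Since $H$ is even in $x$ and $h(0)=\Ds h(0)=0$, Lemma \ref{lem:hopf} shows that $H$ takes both signs in $D$. So some nodal domain $\Omega'\neq\Omega$ meets $D$. It does not meet $\Gamma$, and therefore $\Omega'\subset D$.

\medskip
\textbf{Step 3.} Iterating Step 2, we obtain nodal domains $\Omega_1,\Omega_2,\dots$ with traces $E_k$ and points $x_k\in E_k$ such that $E_{k+1}\subset[0,x_k)$. The points $x_k$ decrease, and so $x_j\notin E_k$ for $k>j$. Hence the domains $\Omega_k$ are pairwise distinct. Their traces $E_2,E_3,\dots$ are thus disjoint subsets of $[0,x_1)$, which contradicts \eqref{eq:measure}.
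\end{proof}

\subsection{Proof of Theorem \ref{thm:shoot}}
Choose $\delta>0$ such that $f'<0$ on $[0,\delta]$. We note that the extension of any centered solution satisfies $\pt_xU\leq0$ on $\HH_+$. This follows from Lemma \ref{lem:mp}, applied to the odd function $u'$ on $\{x>0\}$.

\medskip
\textbf{Part (i).} Let $h=u-v$. Since $f$ is locally Lipschitz, $|\Ds h|\leq L|h|$. By Lemma \ref{lem:nodal}, it suffices to exclude a nodal domain $\Omega$ that avoids the axis. Such a set is open in $\HH$, and $H=0$ on $\pt\Omega$. After exchanging $u$ and $v$ if necessary, we have $H>0$ in $\Omega$.

Fix $R$ with $u\leq\delta$ on $[R,\infty)$, and set
\be\label{eq:J}
J=\{x\in[0,R]\mid(x,0)\in\overline\Omega\}.
\ee
For $\tau\geq0$, let $z_\tau=u(\cdot+\tau)-v$. We claim that
\be\label{eq:slide}
z_\tau\leq0\ \mbox{ on $J$}\quad\Longrightarrow\quad Z_\tau\leq0\ \mbox{ in $\Omega$}.
\ee
Indeed, $Z_\tau\leq H=0$ on $\pt\Omega$. If \eqref{eq:slide} failed, Lemma \ref{lem:mp} would give a point $x_0>R$ with $z_\tau(x_0)>0$ and $\Ds z_\tau(x_0)\geq0$. But then $0<v(x_0)<u(x_0+\tau)\leq\delta$, and so
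$$
\Ds z_\tau(x_0)=f(u(x_0+\tau))-f(v(x_0))<0 .
$$
This proves \eqref{eq:slide}.

Since $Z_0>0$ in $\Omega$, it follows from \eqref{eq:slide} that the compact set $J$ is nonempty and $\max_Jz_0>0$. For large $\tau$, we have $\max_Jz_\tau<0$. Hence there are $\tau>0$ and $x_0\in J$ with $z_\tau(x_0)=\max_Jz_\tau=0$. As $u$ is strictly decreasing on $[0,\infty)$, we have $h(x_0)>z_\tau(x_0)=0$, and therefore $(x_0,0)\in\Omega$.

By \eqref{eq:slide}, $Z_\tau\leq0$ near this point. Moreover $\Ds z_\tau(x_0)=0$ by the equation. Lemma \ref{lem:hopf} now gives $v=u(\cdot+\tau)$. This is impossible, since both $u$ and $v$ have their only maximum at the origin.

\medskip
\textbf{Part (ii).} We first check that $u''(0)<0$. Otherwise $u''(0)=0$, so that $u'(\xi)=O(|\xi|^3)$ and $u''(\xi)=O(\xi^2)$. Differentiating the equation twice gives $\Ds u''(0)=0$. On the other hand, integration by parts yields
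$$
\Ds u''(0)=-2C_s\int_0^\infty\frac{u''(\xi)}{\xi^{1+2s}}\,d\xi=-2(1+2s)C_s\int_0^\infty\frac{u'(\xi)}{\xi^{2+2s}}\,d\xi>0 .
$$
So $u''(0)<0$. Since $w\in C^1(\R)$ is even with $w(0)=0$, the quotient $w/|u'|$ extends continuously to $[0,\infty)$, with value zero at the origin.

We apply Lemma \ref{lem:nodal} to $h=w$. Suppose that a nodal domain $\Omega$ avoids the axis. We may assume that $W>0$ in $\Omega$. Define $J$ by \eqref{eq:J}, and now put $z_\tau=w+\tau u'$ for $\tau\geq0$. Then \eqref{eq:slide} holds again, because $Z_\tau\leq W$ on $\HH_+$ and $\Ds z_\tau=f'(u)z_\tau$ with $f'(u)<0$ on $[R,\infty)$.

The case $\tau=0$ shows that $w$ is positive somewhere on $J$. Hence $\tau=\max_J(w/|u'|)$ is positive, and it is attained at a point $x_0>0$ with $w(x_0)>0$. Thus $(x_0,0)\in\Omega$ and $z_\tau(x_0)=\Ds z_\tau(x_0)=0$. By \eqref{eq:slide} and Lemma \ref{lem:hopf}, we get $w=-\tau u'$. This is impossible, since $w$ is even and $u'\not\equiv0$ is odd. \hfill$\qed$

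\subsection{Proof of Theorem \ref{thm:finite}}
Let $X$ be the Banach space of even functions in $L^2(\R)\cap C_0(\R)$. By Corollary \ref{cor:compact}, the centered ground states form a compact subset of $X$. Suppose that this set is infinite. Then its accumulation points form a nonempty compact set. We choose an accumulation point $u$ for which $u(0)$ is largest.

The function $g$ is holomorphic near $[0,u(0)]$, with $g(0)=g'(0)=0$. Hence
$$
\mathbf F(v)=v-K_1*g(v)
$$
is a real-analytic map from a neighborhood of $u$ in $X$ to $X$. The operator $w\mapsto K_1*(g'(u)w)$ is compact on $X$. To see this, approximate $K_1$ in $L^1$ and $g'(u)$ in $L^\infty$ by even functions in $C_c^\infty(\R)$. Thus $\mathbf F'(u)$ is Fredholm of index zero. Its kernel is nontrivial, because $u$ is not an isolated zero of $\mathbf F$. By Theorem \ref{thm:shoot} (ii), the kernel is one-dimensional and complementary to $\{v\in X\mid v(0)=0\}$.

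The analytic Lyapunov--Schmidt reduction provides, for small $|t|$, a real-analytic curve $u_t\in X$ with
$$
u_0=u,\qquad u_t(0)=u(0)+t,
$$
and a real-analytic scalar function $\beta$ such that the zeros of $\mathbf F$ near $u$ are exactly the $u_t$ with $\beta(t)=0$. The zeros of $\beta$ accumulate at $0$. Hence $\beta\equiv0$, and $u_t=K_1*g(u_t)$ for all small $t$.

Since $u_t$ is uniformly close to $u>0$, we have $g(u_t)\geq\frac12\min\{u_t,0\}$. As $\int K_1=1$, this gives $\inf u_t\geq\frac12\inf u_t$, and so $u_t\geq0$. Moreover, $t\mapsto u_t$ is a smooth curve of critical points of $S_g$ in $H^s(\R)$, so the action is constant along it. Therefore all $u_t$ are ground states. For $t>0$ they are accumulation points with $u_t(0)>u(0)$, contrary to the choice of $u$. \hfill$\qed$

\appendix

\section{Moving Planes}\label{sec:planes}

We prove Proposition \ref{prop:sym}. Choose $\delta$ and $R$ such that $f'<0$ on $[0,\delta]$ and $u(x)\leq\delta$ for $|x|\geq R$. For $\lambda\in\R$, put
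$$
z_\lambda(x)=u(x)-u(2\lambda-x),\qquad\Omega_\lambda=(\lambda,\infty)\times[0,\infty).
$$
Then $Z_\lambda=0$ on $\pt\Omega_\lambda$, and $|\Ds z_\lambda|\leq L|z_\lambda|$ with $L$ independent of $\lambda$. We call $\lambda$ {\em good} if $Z_\lambda\leq0$ in $\Omega_\lambda$.

If $\lambda$ is not good, Lemma \ref{lem:mp} gives a point $x_\lambda>\lambda$ with
$$
z_\lambda(x_\lambda)>0,\qquad\Ds z_\lambda(x_\lambda)\geq\frac{C_s}{2s}(x_\lambda-\lambda)^{-2s}z_\lambda(x_\lambda).
$$
Hence $x_\lambda\geq\lambda+d$ for some $d>0$ independent of $\lambda$. Also $|x_\lambda|\leq R$, since otherwise $\Ds z_\lambda(x_\lambda)<0$ by the choice of $\delta$. In particular, every $\lambda\geq R$ is good.

If all $\lambda\geq a$ are good, then $u$ is nonincreasing on $[a,\infty)$. As $u$ is not monotone on $\R$, some $\lambda$ is not good. Let $\lambda_0$ be the supremum of all such $\lambda$. By continuity, $\lambda_0$ is good. Take $\lambda_k\uparrow\lambda_0$ that are not good, with $x_{\lambda_k}\to x_0\geq\lambda_0+d$. Then $z_{\lambda_0}(x_0)=0$, and thus $\Ds z_{\lambda_0}(x_0)=0$. Lemma \ref{lem:hopf} gives $z_{\lambda_0}\equiv0$.

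After a translation, $u$ is therefore even and $u'\leq0$ on $(0,\infty)$. By Lemma \ref{lem:mp}, the extension of $u'$ is nonpositive in $\Omega_0$. If $u'(x_0)=0$ for some $x_0>0$, then $\Ds u'(x_0)=0$, and Lemma \ref{lem:hopf} would give $u'\equiv0$. Hence $u'<0$ on $(0,\infty)$. \hfill$\qed$

\end{document}
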